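\documentclass{amsart}

\usepackage{amsmath, amssymb, mathrsfs}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Order}{\mathcal{O}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Affine}{\mathbb{A}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Ga}{\mathbf{G}_{a}}
\newcommand{\Gm}{\mathbf{G}_{m}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\ab}{\overline{a}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Subadditivity of Kodaira dimension]
{Subadditivity of Kodaira dimension in positive characteristic without integral models}
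\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Iitaka--Viehweg inequality in every positive characteristic,
over an arbitrary base and in all dimensions,
when the geometric generic fiber has a smooth projective model of general type.
We prove it also when such a model has torsion canonical class
of order prime to the characteristic.
For non-smooth generic fibers,
it suffices that the smooth locus be of log general type,
and wound unipotent groups show that some such condition is necessary.
The forms we need are obtained as solutions of non-linear equations
in the Cartier operator,
which forces them to be integral at all divisorial valuations simultaneously.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

\subsection{Background}

Let $k$ be an algebraically closed field of characteristic $p > 0$
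and $f \colon \X \to Z$ a surjective morphism
of smooth projective varieties over $k$.
Put $K = k(Z)$.
We assume that the generic fiber $X$ of $f$ is geometrically integral,
of dimension $d \ge 1$.
It is regular, but it need not be smooth over $K$.
The \emph{variation} $\Var(f)$ is the least transcendence degree over $k$
of an algebraically closed subfield $K_{0} \subset \Kb$
such that $X_{\Kb}$ is birational to a variety defined over $K_{0}$.
The following is the characteristic $p$ form
of a conjecture of Iitaka, as strengthened by Viehweg \cite{Vie83}.

\begin{conjecture} \label{0001}
Let $Y$ be a smooth projective variety over $\Kb$ birational to $X_{\Kb}$.
If $\kappa(Z) \ge 0$, then
\[
\kappa(\X) \ge \kappa(Y) + \max\{\kappa(Z), \Var(f)\}.
\]
\end{conjecture}

The problem is to find relative pluricanonical forms
with no poles along vertical divisors.
For abelian varieties and curves,
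one can use N\'eron models \cite{BLR90}, stable models and their moduli.
In characteristic zero, Hodge theory goes much further:
Koll\'ar \cite{Kol87} settled the case where $Y$ is of general type,
and Kawamata \cite{Kaw85} the case where $Y$ has a good minimal model.

In characteristic $p$, the sheaf $f_{\ast} \omega_{\X / Z}$
can have negative quotients \cite{MB81}.
The inequality $\kappa(\X) \ge \kappa(Y) + \kappa(Z)$ is known
for $d = 1$ by Chen--Zhang \cite{CZ15}
and for $\dim \X = 3$, $p > 5$ by Ejiri--Zhang \cite{EZ18}.
Patakfalvi \cite{Pat14, Pat18} and Ejiri \cite{Eji17}
obtained it in higher dimensions under conditions on the fibers
when the base is of general type or a curve.
For an arbitrary base it has, to our knowledge, remained open
even when $X$ is smooth with ample canonical bundle.

One may also ask for the inequality with $\kappa(X)$ in place of $\kappa(Y)$.
This fails by examples of Cascini--Ejiri--Koll\'ar--Zhang \cite{CEKZ21},
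in which $X$ is a curve whose smooth locus is a form of the affine line.

Our starting point is a computation of Overkamp--Suzuki.
In their work on global N\'eron models of wound unipotent groups,
they determine the local N\'eron models
of the group $\nu(r)$ of top forms fixed by the Cartier operator
\cite[Proposition 8.2]{OS}.
The defining equation itself forces every solution
to be integral, in the logarithmic sense, at every place.
A general variety has no non-zero regular form fixed by the Cartier operator.
We show that certain non-linear equations retain the integrality property
and have enough solutions.

\subsection{Main results}

Let $U \subset X$ be the smooth locus.
A \emph{log model} of $X_{\Kb}$ is a pair $(Y, D)$,
where $Y$ is a smooth projective variety over $\Kb$ birational to $X_{\Kb}$
and $D$ is a reduced simple normal crossing divisor on $Y$,
subject to the following condition:
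either $D = 0$,
or the birational map is a morphism $Y \to X_{\Kb}$
sending $D$ into the complement of $U_{\Kb}$.
A log model with $D = 0$ exists if $X$ is smooth,
and also if $d \le 3$ by \cite{CP09}.

\begin{theorem} \label{0002}
Assume that $\kappa(Z) \ge 0$.
Let $(Y, D)$ be a log model of $X_{\Kb}$.
\begin{enumerate}
\item \label{0003}
If $K_{Y} + D$ is big, then
$\kappa(\X) \ge d + \max\{\kappa(Z), \Var(f)\}$.
\item \label{0004}
If $m K_{Y} \sim 0$ for some $m \ge 1$ prime to $p$, then
$\kappa(\X) \ge \max\{\kappa(Z), \Var(f)\}$.
\end{enumerate}
\end{theorem}

The two parts are proved in Sections \ref{0050} and \ref{0060}.
Part \eqref{0003} with $D = 0$ is Koll\'ar's theorem in characteristic $p$.
Nothing is assumed about the closed fibers of $f$,
about the canonical ring of $Y$
or about the action of Frobenius on the cohomology of $Y$.
In particular, Part \eqref{0004} covers supersingular Calabi--Yau fibers.

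Allowing $D \ne 0$ lets us treat many geometrically uniruled fibers.
For curves, very few exceptions remain:

\begin{corollary} \label{0005}
Assume that $d = 1$ and that $U$ is not a form of $\Affine^{1}$ or of $\Gm$.
Then $\kappa(\X) \ge \kappa(X) + \kappa(Z)$.
\end{corollary}

Indeed, let $Y$ be the normalization of $X_{\Kb}$
and $D$ the complement of $U_{\Kb}$ in $Y$.
Then either $K_{Y} + D$ has positive degree,
or $X$ is smooth of genus at most one.

The first exception cannot be removed,
and it has analogues in all dimensions.
The Kodaira dimension of a function field is recalled in Section \ref{0020}.

\begin{theorem} \label{0006}
Let $K$ be a finitely generated field over $k$.
Let $G$ be either a smooth connected non-proper algebraic group over $K$
or a form of an affine space of positive dimension.
Put $L_{n} = K(G^{n})$.
\begin{enumerate}
\item \label{0007}
We have $\kappa(L_{n} / K) = -\infty$ for all large $n$.
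\item \label{0008}
If $\kappa(K / k) \ge 0$ and $\kappa(L_{1} / K) \ge 0$,
then there is an $n \ge 0$ such that
\[
\kappa(L_{n} / k) \ge 0, \qquad
\kappa(L_{n + 1} / L_{n}) \ge 0, \qquad
\kappa(L_{n + 1} / k) = -\infty.
\]
\end{enumerate}
\end{theorem}

For example, the wound group $y^{p} = x + t x^{p}$,
with $t \notin K^{p}$ and $p \ge 3$,
satisfies $\kappa(L_{1} / K) \ge 0$.

We do not prove Conjecture \ref{0001} for other fibers,
for instance when $0 < \kappa(Y) < d$,
and we do not know whether forms of $\Gm$ are true exceptions
in Corollary \ref{0005}.

\subsection{Outline of proof}

To a divisorial valuation of $k(\X)$
and an extension $w$ of it to $\Kb(Y)$,
we attach a logarithmic order $\ab_{w}$
on relative pluricanonical forms.
This is a variant of Temkin's K\"ahler seminorm \cite{Tem16}.
The iterated Cartier operator $T_{q}$ satisfies
$\ab_{w}(T_{q} \xi) \ge \ab_{w}(\xi) / q$ (Section \ref{0030}).
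Suppose that forms $\eta_{1}, \dots, \eta_{N}$ satisfy
\begin{equation} \label{0009}
\eta_{i} = T_{q}\bigl(P_{i}(\eta_{1}, \dots, \eta_{N})\bigr),
\end{equation}
where the $P_{i}$ are homogeneous polynomials of degree less than $q$
with coefficients in $k$.
Then $\ab_{w}(\eta_{i}) \ge 0$ for all $w$,
and such forms give pluricanonical forms on $\X$ (Section \ref{0040}).

If coefficients in $\Kb$ are allowed,
solutions of \eqref{0009} come from the surjectivity
of the Frobenius trace on sufficiently positive linear systems,
a tool used in \cite{Sch14, Pat14, Eji17}.
The new point is that the scheme of solutions
is finite and flat over the space of coefficients.
Hence the solutions with coefficients in $k$ are Zariski dense in it
(Proposition \ref{0043}).

The variation is detected by determinants of Cartier operators.
They play the role of the Pl\"ucker coordinates
in the arguments of Viehweg and Koll\'ar \cite{Vie83, Kol90}.
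For Part \eqref{0004}, we insert such a determinant into the equation
in order to cancel an auxiliary polarization,
in the spirit of \cite{Vie95}.

Theorem \ref{0006} is proved in Section \ref{0070}.
The use of fiber powers there is taken from \cite{CEKZ21}.
In place of explicit resolutions,
we bound a conductor independently of the number of factors.

\subsection{Conventions}

All fields $M$ have characteristic $p$ and satisfy $[M : M^{p}] < \infty$.
The letter $q$, with or without decorations, denotes a power of $p$.
Valuations are additive and real-valued, and are not normalized.
For a subspace $W$ of a graded algebra,
$W^{j}$ is the span of the products of $j$ elements of $W$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Review of pluricanonical forms}
\label{0020}

Let $M$ be a finitely generated field over a field $k_{0}$.
A valuation $v$ of $M / k_{0}$ is \emph{divisorial}
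if its ring $\Order_{v}$ is the local ring of a prime divisor
on a normal model of $M$.
Write $e(v)$ for the positive generator of its value group.
The extensions of $v$ to a finite extension of $M$ are divisorial.
Its restriction to an intermediate field of $M / k_{0}$
is divisorial or trivial.

Let $[M : M^{p}] = p^{\rho}$
and let $\omega_{M}$ be the $\rho$-th exterior power
of the space of absolute differentials of $M$.
A prime element $\pi$ and lifts $u_{2}, \dots, u_{\rho}$
of a $p$-basis of the residue field
form a $p$-basis of $\Order_{v}$.
Put
\[
\lambda_{v} = \dlog \pi \wedge \dlog u_{2} \wedge \dots \wedge \dlog u_{\rho}.
\]
For $g \in M^{\times}$, the form $\dlog g$ lies in the $\Order_{v}$-span
of $\dlog \pi$ and the $\dlog u_{i}$.
Hence $\lambda_{v}$ is well-defined up to a unit,
and so is the \emph{logarithmic order}
\[
a_{v}(g \lambda_{v}^{m}) = v(g) \qquad (g \in M,\ m \in \Z).
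\]
Any wedge product of $\rho$ forms $\dlog g$ has $a_{v} \ge 0$.
A form $\eta$ of degree $m \ge 0$ is regular at $v$
if and only if $a_{v}(\eta) \ge m\, e(v)$.
For the trivial valuation, we give every non-zero form the order $0$.

Let $K$ be an intermediate field with $M / K$ separable.
With $\omega_{M / K} = \det \Omega^{1}_{M / K}$,
we have $\omega_{M} = \omega_{M / K} \otimes_{K} \omega_{K}$.
For $\eta \in \omega_{M / K}^{m}$, define
\begin{equation} \label{0021}
a_{v / K}(\eta) = a_{v}(\eta \varphi) - a_{v | K}(\varphi),
\end{equation}
where $\varphi$ is any non-zero element of $\omega_{K}^{m}$.
Wedge products of forms $\dlog g$ again have $a_{v / K} \ge 0$.

Suppose that $M / k_{0}$ is a regular extension.
Let $P_{m}(M / k_{0})$ be the space of $\eta \in \omega_{M / k_{0}}^{m}$
with $a_{v / k_{0}}(\eta) \ge m\, e(v)$ for all divisorial $v$.
Its formation commutes with separable algebraic extensions of $k_{0}$.
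The \emph{Kodaira dimension} $\kappa(M / k_{0})$ is $-\infty$
if $P_{m} = 0$ for all $m > 0$.
Otherwise it is the transcendence degree of the field
generated by ratios of elements of the same $P_{m}$.
A form that is regular at the center of $v$ on a regular model
is regular at $v$.
Thus these are the usual invariants of a regular proper model,
if there is one.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Logarithmic orders under base change}
\label{0030}

We use the trace map $\Tr \colon \omega_{M'} \to \omega_{M}$
of a finite extension $M' / M$.
If $M' / M$ is separable, it is induced by the field trace.
If $M' = M(x)$ is purely inseparable of degree $p$,
it is the $M$-linear map given by
\[
\Tr(x^{i} \dlog x \wedge \beta)
=
\begin{cases}
\dlog(x^{p}) \wedge \beta & \text{if } i = 0, \\
0 & \text{if } 0 < i < p,
\end{cases}
\]
for $(\rho - 1)$-forms $\beta$ on $M$.
This is independent of $x$
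(\cite[Theorem 1]{Tat52}, \cite[\S 16]{Kun86}).
In general we compose these maps along a tower.
The trace has norm one for the logarithmic order:

\begin{proposition} \label{0031}
Let $v$ be a divisorial valuation of $M$ and $\gamma$ a real number.
Then $\Tr$ maps
$\{\xi \in \omega_{M'} : a_{w}(\xi) \ge \gamma \text{ for all } w | v\}$
onto $\{\xi \in \omega_{M} : a_{v}(\xi) \ge \gamma\}$.
\end{proposition}

\begin{proof}
It suffices to treat the two basic cases.
The integral closure $B$ of $\Order_{v}$ in $M'$ is finite free over $\Order_{v}$.

Let $M' / M$ be separable.
Since $B$ is a local complete intersection over $\Order_{v}$,
its different equals its K\"ahler different \cite[Tag 0BWG]{Sta}.
This says that the module $\{a_{w} > 0 \text{ for all } w\}$ of regular forms
is the largest $B$-submodule whose trace lies in $\{a_{v} > 0\}$.
Multiplying by powers of a prime element of $\Order_{v}$ gives the inclusion.
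The module $\{a_{w} \ge 0 \text{ for all } w\}$ is strictly larger,
so its trace is all of $\{a_{v} \ge 0\}$.
Rescaling again gives the surjectivity.

Let $M' / M$ be purely inseparable of degree $p$.
If it is ramified, let $x$ be a prime element of $B$.
If not, let $x \in B$ generate the residue field extension.
In both cases, we may take $\lambda_{w} = \dlog x \wedge \beta$
and $\lambda_{v} = \dlog(x^{p}) \wedge \beta$ with the same $\beta$.
For $g = \sum_{i < p} c_{i} x^{i}$ with $c_{i} \in M$,
we have $w(g) = \min_{i} w(c_{i} x^{i})$
and $\Tr(g \lambda_{w}) = c_{0} \lambda_{v}$.
The claim follows.
\end{proof}

Let $K / k_{0}$ be finitely generated
and let $L / K$ be a finitely generated regular extension
of transcendence degree $d$.
Put $\Lb = L \otimes_{K} \Kb$.
Fix a divisorial valuation $v$ of $L / k_{0}$
and an extension $w$ of $v$ to $\Lb$.
For a finite extension $K' \subset \Kb$ of $K$,
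the restriction of $w$ to $L K'$ defines the order $a_{w / K'}$.
It can only decrease as $K'$ grows:

\begin{proposition} \label{0032}
If $K' / K$ is finite and normal,
then $a_{w / K'}(\eta) \le a_{v / K}(\eta)$ for all $\eta \in \omega_{L / K}$.
\end{proposition}

\begin{proof}
Choose $\varphi \in \omega_{K}$ of order $0$.
By Proposition \ref{0031}, we can write $\varphi = \Tr \varphi'$,
where $\varphi' \in \omega_{K'}$ has non-negative order
at all extensions of $v | K$.
(This is clear if $v | K$ is trivial.)
The definition of the trace gives $\Tr(\eta \varphi') = \eta \varphi$.
By the same proposition,
\[
a_{v / K}(\eta) = a_{v}(\eta \varphi)
\ge \min_{w' | v} a_{w'}(\eta \varphi')
\ge \min_{w' | v} a_{w' / K'}(\eta).
\]
The extensions $w'$ of $v$ to $L K'$ are conjugate under $\Aut(K' / K)$,
so the terms of the last minimum are all equal.
\end{proof}

Choose a separating transcendence basis $x_{1}, \dots, x_{d}$ of $L / K$
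and put $\lambda = \dlog x_{1} \wedge \dots \wedge \dlog x_{d}$.
For $g \in \Lb$ and $m \in \Z$, define
\[
\ab_{w}(g \lambda^{m}) = w(g) + m \inf_{K'} a_{w / K'}(\lambda),
\]
where $K'$ runs over the finite normal extensions of $K$.
The infimum is non-negative.
By Proposition \ref{0032}, $\ab_{w}$ is the limit of the $a_{w / K'}$,
so it does not depend on $\lambda$.

The Cartier operator $C$ on $\omega_{\Lb / \Kb}$ is given by
$C(\sum_{I} g_{I}^{p} x^{I} \lambda) = g_{0} \lambda$,
where $I$ runs over $\{0, \dots, p - 1\}^{d}$.
For $q = p^{e}$ and $m \in \Z$, it induces a map
\[
T_{q} \colon \omega_{\Lb / \Kb}^{1 + q (m - 1)} \to \omega_{\Lb / \Kb}^{m},
\qquad
\xi \theta^{q} \mapsto C^{e}(\xi) \theta,
\]
where $\xi$ has degree $1$ and $\theta$ has degree $m - 1$.
The map $T_{q}$ is additive and satisfies $T_{q}(g^{q} \xi) = g T_{q}(\xi)$.
The following estimate is the source of all our integrality statements.

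\begin{proposition} \label{0033}
We have $\ab_{w}(T_{q} \xi) \ge \ab_{w}(\xi) / q$.
\end{proposition}

\begin{proof}
It is enough to treat $C$.
Let $\xi = \sum_{I} g_{I}^{p} x^{I} \lambda$ be defined
over a finite normal extension $K'$.
Put $L' = L K'$ and $K'' = K'^{1 / p}$, so that $g_{I} \in L K''$.
Choose a $p$-basis $(t_{i})$ of $K'$
such that $\varphi = \bigwedge \dlog t_{i}$ has order $0$.
Then $\varphi'' = \bigwedge \dlog t_{i}^{1 / p}$ has order $0$ on $K''$.
The trace of $\xi \varphi$ from $L'$ to $M = L'^{p} K'$ is
\[
g_{0}^{p} \dlog(x_{1}^{p}) \wedge \dots \wedge \dlog(x_{d}^{p}) \wedge \varphi.
\]
This is the image of $g_{0} \lambda \varphi''$
under the isomorphism $L K'' \to M$, $y \mapsto y^{p}$,
which multiplies valuations by $p$.
Proposition \ref{0031} therefore gives
$p\, a_{w / K''}(C \xi) \ge a_{w / K'}(\xi)$.
Now let $K'$ grow.
\end{proof}

For valuations trivial on $K$,
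we also need to know how much the order decreases.

\begin{proposition} \label{0034}
Assume that $v$ is trivial on $K$.
Let $\eta \in \omega_{L / K}$ be non-zero.
\begin{enumerate}
\item \label{0035}
Let $K' / K$ be finite and purely inseparable.
Let $\tau \colon L K' \to L$ be the $L$-linear extension
of a non-zero $K$-linear form on $K'$.
Then
\[
a_{v / K}(\eta) - a_{w / K'}(\eta)
= \max_{g \in (L K')^{\times}} \bigl(w(g) - v(\tau g)\bigr).
\]
\item \label{0036}
If $\Order_{v}$ is not geometrically regular over $K$,
then $a_{v / K}(\eta) \ge \ab_{w}(\eta) + e(v)$.
\end{enumerate}
\end{proposition}

Statement \eqref{0036} is closely related
to the divisibility of conductors by $p - 1$ \cite{Tat52, PW22}.

\begin{proof}
\eqref{0035}
There are non-zero $\varphi \in \omega_{K}$ and $\varphi' \in \omega_{K'}$
with $\Tr(c \varphi') = \tau(c) \varphi$ for all $c \in K'$.
Then $\Tr(g \eta \varphi') = \tau(g) \eta \varphi$ for all $g \in L K'$.
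Proposition \ref{0031} says that
$v(\tau g) + a_{v / K}(\eta) \ge w(g) + a_{w / K'}(\eta)$,
with equality for some $g \ne 0$.

\eqref{0036}
Let $\pi$ be a prime element of $\Order_{v}$.
The local ring $B = \Order_{v} \otimes_{K} K^{1 / p}$
is not regular \cite[Tag 07E5]{Sta}.
We have
\[
B / \pi B \cong l[y_{1}, \dots, y_{j}] / (y_{1}^{p}, \dots, y_{j}^{p})
\]
for a field $l$ and some $j \ge 0$.
To see this, adjoin first the $p$-th roots of a maximal subset of a $p$-basis of $K$
that remains $p$-independent in $\Order_{v} / \pi \Order_{v}$.
Lift the $y_{i}$ to $B$.
Then $y_{i}^{p} \in \pi \Order_{v}$,
and the maximal ideal of $B$ is generated by $\pi$ and the $y_{i}$.
As this ideal is not principal,
either $j \ge 2$, or $j = 1$ and $y_{1}^{p} \in \pi^{2} \Order_{v}$.
Put $g = (y_{1} y_{2})^{p - 1}$ in the first case
and $g = y_{1}^{p - 1}$ in the second.
Then $w(g) \ge 2 (p - 1) e(v) / p \ge e(v)$.
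Since $g \notin \pi B$, we can choose $\tau$ on $K^{1 / p}$ with $v(\tau g) = 0$.
Apply \eqref{0035}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Integral forms}
\label{0040}

Until the end of Section \ref{0060},
we work in the situation of Theorem \ref{0002},
with $k_{0} = k$ and $L = k(\X)$.
The letter $w$ runs over all extensions to $\Lb$
of all divisorial valuations of $L / k$.

\begin{definition} \label{0041}
A form $\eta \in \omega_{\Lb / \Kb}^{m}$ with $m \ge 0$ is \emph{integral}
if it is regular on $U_{\Kb}$ and $\ab_{w}(\eta) \ge 0$ for all $w$.
Let $E \subset \Lb$ be the field generated over $k$
by the ratios of integral forms of equal degree.
\end{definition}

The integral forms constitute a graded $k$-algebra.
It is stable under $\Aut(\Kb / K)$,
and under the maps $T_{q}$ by Proposition \ref{0033}.
Let $E_{Z} \subset K$ be the field generated
by ratios of pluricanonical forms on $Z$ of equal degree.
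The next result reduces Theorem \ref{0002} to showing that $E$ is large.

\begin{proposition} \label{0042}
If there is a non-zero integral form of positive degree,
then $\kappa(\X) \ge \trdeg_{k}(E E_{Z})$.
\end{proposition}

\begin{proof}
Let $\eta$ be integral, with conjugates $\eta_{1}, \dots, \eta_{n}$ over $K$.
For large $q$, the coefficients of $\prod_{i} (t - \eta_{i})^{q}$
are integral forms defined over $K$.
Thus the algebra of integral forms is an integral extension
of its graded subalgebra of forms defined over $K$.
In particular, this subalgebra is non-zero in some positive degree,
and $E$ is algebraic over its field of ratios $E'$.

Let $\eta \in \omega_{L / K}^{m}$ be integral
and $\varphi \in H^{0}(Z, m K_{Z})$.
We claim that $\eta \varphi$ is regular on $\X$.
Let $v$ be the valuation of a prime divisor of $\X$.
If $v$ is non-trivial on $K$,
then \eqref{0021} and Proposition \ref{0032} give
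\[
a_{v}(\eta \varphi)
\ge \ab_{w}(\eta) + a_{v | K}(\varphi)
\ge m\, e(v | K) \ge m\, e(v).
\]
If $v$ is trivial on $K$, it corresponds to a point of codimension one on $X$.
If this point lies in $U$, then $\eta$ is regular there by definition.
Otherwise Proposition \ref{0034} \eqref{0036} gives
$a_{v}(\eta \varphi) \ge \ab_{w}(\eta) + m\, e(v) \ge m\, e(v)$.
This proves the claim.

Since $\kappa(Z) \ge 0$, multiplying by powers to match degrees shows that
$E'$ and $E_{Z}$ both lie in the field of ratios
of pluricanonical forms on $\X$.
\end{proof}

Next we show how to solve equations of the type \eqref{0009}
with constant coefficients.

\begin{proposition} \label{0043}
Let $V$ be a finite-dimensional $\Kb$-vector space
and let $\Phi_{1}, \dots, \Phi_{s} \colon V^{\oplus N} \to V$ be maps.
Assume that the $q$-th powers of their coordinates
are polynomial functions of degree less than $q$.
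For a matrix $c = (c_{i h})$ over $\Kb$, consider the system
\begin{equation} \label{0044}
\eta_{i} = \sum_{h = 1}^{s} c_{i h} \Phi_{h}(\eta_{1}, \dots, \eta_{N})
\qquad (1 \le i \le N).
\end{equation}
Then every solution, for any $c$,
lies in the Zariski closure of the set of solutions
for matrices with entries in $k$.
\end{proposition}

\begin{proof}
Let $z_{1}, \dots, z_{n}$ be the coordinates of $V^{\oplus N}$.
Raised to the $q$-th power, the system reads $z_{a}^{q} = g_{a}(c, z)$,
where $g_{a}$ is a polynomial of degree less than $q$ in $z$.
These equations define a closed subscheme
$I \subset \Affine^{N s}_{\Kb} \times V^{\oplus N}$.
Their leading terms $z_{a}^{q}$ are monic and pairwise coprime.
Hence $\Order(I)$ is free over $\Kb[c]$,
with basis the monomials in $z$ with all exponents less than $q$.
The projection $I \to \Affine^{N s}_{\Kb}$ is therefore open.
The matrices over the infinite field $k$ are dense in $\Affine^{N s}_{\Kb}$,
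so their inverse image is dense in $I$.
\end{proof}

Finally, we need a substitute for the Wronskian.
By a \emph{$q^{-1}$-linear map} we mean an additive map $\psi \colon \Lb \to \Lb$
with $\psi(g^{q} y) = g \psi(y)$.

\begin{proposition} \label{0045}
Let $z_{1}, \dots, z_{N} \in \Lb^{\times}$ be elements
whose ratios generate $\Lb$ over $\Kb$.
Let $y_{1}, \dots, y_{s} \in \Lb$ be linearly independent over $\Kb$.
Let $q$ be sufficiently large and $\psi$ a non-zero $q^{-1}$-linear map.
Then for all large $n$,
there are monomials $\nu_{1}, \dots, \nu_{s}$ of degree $n$ in the $z_{i}$
such that $\det(\psi(y_{i} \nu_{a}))_{i, a} \ne 0$.
\end{proposition}

\begin{proof}
The dimension of the space of $\Lb^{q}$-linear relations among the $y_{i}$
is non-increasing in $q$.
Once it is constant, the reduced echelon basis of this space is independent of $q$,
and so has entries in $\bigcap_{q} \Lb^{q} = \Kb$.
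Hence the $y_{i}$ are linearly independent over $\Lb^{q}$ for large $q$.
For large $n$, the monomials of degree $n$ span $\Lb$ over $\Lb^{q}$.
It remains to note that the $\Lb^{q}$-bilinear form
$(y, \nu) \mapsto \psi(y \nu)^{q}$ on $\Lb$ is non-degenerate.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Subadditivity: fibers of log general type}
\label{0050}

Let $(Y, D)$ be a log model and put $\omega = \omega_{Y}(D)$.
Every global section of $\omega^{m}$ is regular on $U_{\Kb}$.
For $D = 0$, this is the birational invariance of pluricanonical forms.
For $D \ne 0$, it holds because $Y \setminus D \to X_{\Kb}$
is an isomorphism over the points of codimension one of $U_{\Kb}$.

Let $F$ be the absolute Frobenius of $Y$.
The formula for $C$ in local coordinates shows that
it defines a surjection $F_{\ast} \omega \to \omega$.
We recall a standard consequence for global sections.

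\begin{proposition} \label{0051}
There is an ample line bundle $\mathcal{N}_{0}$ on $Y$ such that the map
\[
H^{0}(Y, \omega \otimes \mathcal{N}^{q}) \to H^{0}(Y, \omega \otimes \mathcal{N})
\]
induced by the Cartier operator is surjective for all $q$
and all line bundles $\mathcal{N}$ with $\mathcal{N} \otimes \mathcal{N}_{0}^{-1}$ nef.
\end{proposition}

\begin{proof}
Let $\mathcal{B}$ be the kernel of $F_{\ast} \omega \to \omega$.
Fujita's vanishing theorem \cite{Fuj83} provides an ample $\mathcal{N}_{0}$
with $H^{1}(Y, \mathcal{B} \otimes \mathcal{N}) = 0$
whenever $\mathcal{N} \otimes \mathcal{N}_{0}^{-1}$ is nef.
This proves the case $q = p$.
The hypothesis on $\mathcal{N}$ passes to $\mathcal{N}^{p}$, so we can iterate.
\end{proof}

For the rest of this section, assume that $\omega$ is big.

\begin{proposition} \label{0052}
There are integral forms of a common degree $m$ prime to $p$
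whose ratios generate $\Lb$ over $\Kb$.
\end{proposition}

\begin{proof}
By Kodaira's lemma, $\omega^{m_{0}}$ contains an ample invertible subsheaf $\mathcal{A}$
for all large $m_{0}$.
Fix such an $m_{0}$ prime to $p$.
Take a large $l$ prime to $p$ and put
\[
m = l m_{0}, \qquad
\mathcal{H} = \mathcal{A}^{l} \subset \omega^{m}, \qquad
W = H^{0}(Y, \mathcal{H}) \subset V = H^{0}(Y, \omega^{m}).
\]
We may assume that $\mathcal{H}$ is very ample,
that its section ring is generated by $W$,
and that Proposition \ref{0051} applies to
$\mathcal{N} = \mathcal{H} \otimes \omega^{-1}$.

Choose $q > 1$ with $q \equiv 1 \bmod m$ and put $j = q - (q - 1) / m$.
Then $j < q$ and $m j = 1 + q (m - 1)$.
In particular, $T_{q}(V^{j}) \subset V$.
The inclusion $\mathcal{H} \subset \omega^{m}$ gives
\[
\omega \otimes \mathcal{N}^{q}
= \mathcal{H}^{q} \otimes \omega^{1 - q}
\subset \mathcal{H}^{j}
\]
as sheaves of rational forms of degree $m j$.
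Hence Proposition \ref{0051} shows that
\begin{equation} \label{0053}
W \subset T_{q}(W^{j}).
\end{equation}

Let $N = \dim W$.
Consider the system \eqref{0044} with
$\Phi_{h}(\eta) = T_{q}(M_{h}(\eta))$,
where $M_{h}$ runs over the monomials of degree $j$ in $N$ variables.
The $q$-th powers of the coordinates of $\Phi_{h}$ are polynomials of degree $j$,
so Proposition \ref{0043} applies.

Let $\eta$ be a non-zero solution for a matrix over $k$.
Given $w$, put $\mu = \min_{i} \ab_{w}(\eta_{i})$.
Since $w$ is trivial on $k$, Proposition \ref{0033} gives $\mu \ge j \mu / q$.
Hence $\mu \ge 0$, and the $\eta_{i}$ are integral.

Let $V' \subset V$ be the $\Kb$-span of the integral forms in $V$.
We have shown that the closed subset $V'^{\oplus N}$
contains all solutions for matrices over $k$.
By Proposition \ref{0043}, it contains all solutions for matrices over $\Kb$.
By \eqref{0053}, a basis of $W$ is such a solution.
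Therefore $W \subset V'$, and $W$ is very ample.
\end{proof}

The same forms recover a field of definition of the fiber:

\begin{proposition} \label{0054}
We have $\trdeg_{k}(E \cap \Kb) \ge \Var(f)$.
\end{proposition}

\begin{proof}
Let $\eta_{1}, \dots, \eta_{N}$ be non-zero forms as in Proposition \ref{0052}.
They map $Y$ birationally onto a subvariety $Y'$ of $\Proj^{N - 1}_{\Kb}$.
Fix $n \ge 1$.
Among the monomials of degree $n$ in the $\eta_{i}$,
choose a basis $y_{1}, \dots, y_{s}$ of their $\Kb$-span.
Let $y = \sum_{i} \gamma_{i} y_{i}$ be another such monomial.
It suffices to show that $\gamma_{i} \in E$,
for then the ideal of $Y'$ is defined over $E \cap \Kb$.

Take $q$ large, and then $n'$ large with $m (n + n') \equiv 1 \bmod q$.
Apply Proposition \ref{0045} after trivializing $\omega_{\Lb / \Kb}$.
We get monomials $\nu_{a}$ of degree $n'$ in the $\eta_{i}$ with
\[
\Delta = \det\bigl(T_{q}(y_{i} \nu_{a})\bigr) \ne 0.
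\]
Replacing $y_{i}$ by $y$ turns $\Delta$ into $\gamma_{i}^{1 / q} \Delta$.
Both determinants are integral forms of the same degree.
Hence $\gamma_{i}^{1 / q} \in E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{0002} \eqref{0003}]
The subfield $(E \cap \Kb) E_{Z}$ of $\Kb$ has transcendence degree
at least $\max\{\kappa(Z), \Var(f)\}$ by Proposition \ref{0054}.
By Proposition \ref{0052},
$E$ contains $d$ elements algebraically independent over $\Kb$.
Apply Proposition \ref{0042}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Subadditivity: fibers with torsion canonical class}
\label{0060}

Now take $D = 0$
and assume that $\omega_{Y}^{m}$ has a nowhere vanishing section $\eta_{0}$,
with $m$ prime to $p$.
In this section, all powers $q$ are taken congruent to $1$ modulo $m$.
Define $q^{-1}$-linear maps
\[
\psi_{q}(g) = T_{q}\bigl(g \eta_{0}^{(1 - q) / m}\bigr) \qquad (g \in \Lb).
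\]
We have $\psi_{q q'} = \psi_{q} \psi_{q'}$.
For $q = p^{e}$, every local homomorphism
$F^{e}_{\ast} \Order_{Y} \to \Order_{Y}$ is of the form $\psi_{q}(g \,\cdot\,)$
with $g$ regular, since $\eta_{0}$ has no zeros.
Put $\alpha_{w} = \ab_{w}(\eta_{0}) / m$.
Proposition \ref{0033} becomes
\begin{equation} \label{0061}
q\, w(\psi_{q} g) \ge w(g) - (q - 1) \alpha_{w}.
\end{equation}

Let $A$ be a very ample divisor on $Y$.
Put $S_{n} = H^{0}(Y, n A) \subset \Lb$ and $V = S_{1}$.
Then $\psi_{q}(S_{q n}) \subset S_{n}$.
After replacing $A$ by a multiple,
we have $S_{n} = V^{n}$ for all $n$
and, by Proposition \ref{0051}, $\psi_{q}(S_{q}) = V$ for all $q$.
The surjectivity survives the insertion of a fixed factor:

\begin{proposition} \label{0062}
For every non-zero $\Delta \in S_{n}$,
there is a $q > n$ with $\psi_{q}(\Delta V^{q - n}) = V$.
\end{proposition}

\begin{proof}
Let $q_{1} = p^{e}$ exceed the multiplicity of the section $\Delta$ at every point.
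A local equation of its divisor is then part of a local basis
of $F^{e}_{\ast} \Order_{Y}$.
Hence
$\psi_{q_{1}}(\Delta \,\cdot\,) \colon F^{e}_{\ast} \Order_{Y}(-n A) \to \Order_{Y}$
is surjective.
By Serre vanishing,
$\psi_{q_{1}}(\Delta S_{q_{1} q_{2} - n}) = S_{q_{2}}$ for large $q_{2}$.
Take $q = q_{1} q_{2}$.
\end{proof}

Fix a basis $e_{1}, \dots, e_{N}$ of $V$.
For $g \in V^{\oplus N}$,
let $\det g \in \Kb$ be its determinant with respect to this basis.

\begin{proposition} \label{0063}
There are a basis $z = (z_{1}, \dots, z_{N})$ of $V$
and a positive multiple $b$ of $m$ with the following property.
For every basis $g$ of $V$ and every $w$,
\[
w(\det g) + b \alpha_{w} \ge \sum_{i} \bigl(w(g_{i}) - \mu_{w}\bigr),
\qquad \text{where } \mu_{w} = \min_{i} w(z_{i}).
\]
\end{proposition}

\begin{proof}
By Proposition \ref{0045}, there are $q_{0} > 1$, $n \ge 1$
and monomials $\nu_{1}, \dots, \nu_{N}$ of degree $q_{0} n - 1$ in $N$ variables
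such that the map
\[
\Theta \colon V^{\oplus N} \to S_{N n}, \qquad
\Theta(z) = \det\bigl(\psi_{q_{0}}(e_{i} \nu_{a}(z))\bigr)_{i, a}
\]
does not vanish at $z = (e_{1}, \dots, e_{N})$.
Choose $q$ as in Proposition \ref{0062} for $\Delta = \Theta(e_{1}, \dots, e_{N})$.
Consider the system \eqref{0044} with
\[
\Phi_{h}(z) = \psi_{q}\bigl(M_{h}(z) \Theta(z)\bigr),
\]
where $M_{h}$ runs over the monomials of degree $q - N n$.
The $(q q_{0})$-th powers of the coordinates of $\Phi_{h}$ are polynomials of degree
\[
q_{0} (q - N n) + N (q_{0} n - 1) = q q_{0} - N.
\]
The tuple $(e_{i})$ is a solution for some matrix over $\Kb$.
Being a basis is an open condition.
Thus Proposition \ref{0043} gives a basis $z$ of $V$
that is a solution for a matrix over $k$.

Applying \eqref{0061} to the system gives
$q \mu_{w} \ge (q - N n) \mu_{w} + w(\Theta(z)) - (q - 1) \alpha_{w}$, that is,
\begin{equation} \label{0064}
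N n \mu_{w} \ge w(\Theta(z)) - (q - 1) \alpha_{w}.
\end{equation}
On the other hand, for any basis $g$ we have
\[
\det\bigl(\psi_{q_{0}}(g_{i} \nu_{a}(z))\bigr) = (\det g)^{1 / q_{0}} \Theta(z).
\]
Expanding the left-hand side and using \eqref{0061}, we get
\begin{equation} \label{0065}
w(\det g) + q_{0} w(\Theta(z))
\ge \sum_{i} w(g_{i}) + N (q_{0} n - 1) \mu_{w} - N (q_{0} - 1) \alpha_{w}.
\end{equation}
Add $q_{0}$ times \eqref{0064} to \eqref{0065}.
This gives the result with $b = N (q_{0} - 1) + q_{0} (q - 1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{0002} \eqref{0004}]
Taking $g = z$ in Proposition \ref{0063} shows that
the non-zero form $(\det z) \eta_{0}^{b / m}$ is integral.
By Proposition \ref{0042},
it remains to prove that $\trdeg_{k} E \ge \Var(f)$.

Embed $Y$ by the basis $z$.
As in the proof of Proposition \ref{0054},
let $y = \sum_{i} \gamma_{i} y_{i}$ be a relation
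among monomials of the same degree in $z$,
with $y_{1}, \dots, y_{s}$ linearly independent over $\Kb$.
It is enough to show that each non-zero coefficient $\gamma = \gamma_{i}$
is algebraic over $E$.

By Proposition \ref{0045}, there is a non-zero determinant
$\Delta = \det(\psi_{q'}(y_{i} \nu'_{a})) \in S_{n'}$,
where the $\nu'_{a}$ are monomials in $z$ of equal degree
and $q'$ divides the degree of $y_{i} \nu'_{a}$.
By Proposition \ref{0062}, there are $q''$
and a monomial $\nu''$ of degree $q'' - n'$ in $z$
such that $h = \psi_{q''}(\Delta \nu'') \in V$ is non-zero.
The same construction with $y$ in place of $y_{i}$
produces $h' = \gamma^{1 / (q' q'')} h$.
Applying \eqref{0061} twice gives a rational number $b' \ge 0$,
independent of $w$, such that
\[
w(h) \ge \mu_{w} - b' \alpha_{w}, \qquad w(h') \ge \mu_{w} - b' \alpha_{w}.
\]
Complete $h$ to a basis of $V$ by $N - 1$ of the $z_{i}$,
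and let $c$ be the determinant of this basis.
Replacing $h$ by $h'$ changes $c$ into $c' = \gamma^{1 / (q' q'')} c$.
Proposition \ref{0063} gives
\[
w(c) + (b + b') \alpha_{w} \ge 0, \qquad w(c') + (b + b') \alpha_{w} \ge 0
\]
for all $w$.
Choose $l \ge 1$ such that $l' = l (b + b') / m$ is an integer.
Then $c^{l} \eta_{0}^{l'}$ and $c'^{l} \eta_{0}^{l'}$ are integral.
Hence a positive power of $\gamma$ lies in $E$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Failure of subadditivity for algebraic groups}
\label{0070}

We now prove Theorem \ref{0006}.
The point is that the pole of a form at infinity
grows with the number of factors,
while the correction term in Proposition \ref{0034} \eqref{0035} does not.

\begin{proposition} \label{0071}
Let $G$ be a smooth geometrically integral variety over a field $K$.
Assume that $G_{\Kb}$ has a non-empty open subset of the form $\Affine^{1} \times B$.
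Then $\kappa(K(G^{n}) / K) = -\infty$ for all large $n$.
\end{proposition}

\begin{proof}
We may assume that $K$ is separably closed and that $B$ is affine.
Then $B$ and the open immersion descend to $K' = K^{1 / q}$ for some $q$.
Put $L_{n} = K(G^{n})$ and
\[
R_{n} = \Order(B^{n})[x_{1}, \dots, x_{n}] \subset L_{n} K'.
\]
Let $w_{n}$ be the divisorial valuation of $L_{n} K'$
given on $R_{n}$ by minus the total degree in the $x_{i}$.
Let $v_{n}$ be its restriction to $L_{n}$.

Write $K' = K(s_{1}, \dots, s_{r})$, where the $s_{i}^{q}$ form a $p$-basis of $K$.
Consider the homomorphism of $L_{n}$-algebras
\[
L_{n} K' \to L_{n} K'[\varepsilon_{1}, \dots, \varepsilon_{r}]
/ (\varepsilon_{1}^{q}, \dots, \varepsilon_{r}^{q}),
\qquad s_{i} \mapsto s_{i} + \varepsilon_{i}.
\]
Write it as $g \mapsto \sum_{I} \partial_{I}(g) \varepsilon^{I}$.
The operator $\tau = \partial_{(q - 1, \dots, q - 1)}$
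extracts the coefficient of $(s_{1} \cdots s_{r})^{q - 1}$,
so it is a linear form as in Proposition \ref{0034} \eqref{0035}.

The $\partial_{I}$ are $L_{1}$-linear on $L_{1} K'$,
and $\Order_{w_{1}}$ is finite over $\Order_{v_{1}}$.
Hence there is a constant $b \ge 0$ with
$w_{1}(\partial_{I} g) \ge w_{1}(g) - b$ for all $I$ and all $g \in L_{1} K'$.
Any $g \in R_{n}$ is a sum of products $g_{1} \cdots g_{n}$,
with $g_{i}$ a function on the $i$-th factor
and $\sum_{i} w_{1}(g_{i}) \ge w_{n}(g)$.
In each term of the Leibniz formula for $\tau(g_{1} \cdots g_{n})$,
at most $r (q - 1)$ factors receive a non-zero index.
Therefore
\begin{equation} \label{0072}
v_{n}(\tau g) \ge w_{n}(g) - b r (q - 1).
\end{equation}
Every element of $L_{n} K'$ can be written as $g / h^{q}$ with $g, h \in R_{n}$,
and $h^{q} \in L_{n}$.
So \eqref{0072} holds on all of $L_{n} K'$.

Let $\eta \in P_{m}(L_{n} / K)$ be non-zero, with $m > 0$.
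It is regular on $G^{n}$, hence on $\Affine^{n} \times B^{n}$.
The form $d x_{1} \wedge \dots \wedge d x_{n}$ has a pole of order $n + 1$
along the hyperplane at infinity.
It follows that $a_{w_{n} / K'}(\eta) \le -m n$.
By \eqref{0072} and Proposition \ref{0034} \eqref{0035},
\[
0 < a_{v_{n} / K}(\eta) \le m \bigl(b r (q - 1) - n\bigr).
\]
Thus $n < b r (q - 1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{0006}]
\eqref{0007}
Proposition \ref{0071} applies directly to forms of affine space.
Let $G$ be a non-proper group.
We may assume that $K$ is separably closed.
By Chevalley's theorem, $G_{\Kb}$ contains $\Ga$ or $\Gm$.
In the first case, the torsor $G_{\Kb} \to G_{\Kb} / \Ga$
is trivial over an affine open subset, so Proposition \ref{0071} applies.
In the second case, $G$ itself contains $\Gm$ \cite[Lemma C.4.4]{CGP15}.
Then $G$ is birational over $K$ to $\Affine^{1} \times (G / \Gm)$,
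and we apply the proposition to this variety.

\eqref{0008}
Dividing by a non-zero element of $\omega_{K}^{m}$
embeds $P_{m}(L_{n} / k)$ into $P_{m}(L_{n} / K)$.
Hence $\kappa(L_{n} / k) = -\infty$ for large $n$ by \eqref{0007}.
As $L_{0} = K$, there is an $n$ with
$\kappa(L_{n} / k) \ge 0$ and $\kappa(L_{n + 1} / k) = -\infty$.

It remains to see that $P_{m}(L_{1} / K) \subset P_{m}(L_{n + 1} / L_{n})$,
where $L_{1}$ is the function field of the last factor.
A divisorial valuation $v$ of $L_{n + 1} / L_{n}$
restricts to a divisorial or trivial valuation $u$ of $L_{1} / K$.
The ring $\Order_{v}$ dominates a local ring of $\Order_{u} \otimes_{K} L_{n}$,
which is regular because $L_{n} / K$ is separable.
A form regular at $u$ is regular on this ring, and hence at $v$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
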